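\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\Hopf}{\mathfrak h}
\newcommand{\Te}{\mathfrak t}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The Homotopy Problem for Harmonic Maps\\ from a Riemann Surface into the Two-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every closed Riemann surface $\Sigma$, the homotopy classes of maps into the round two-sphere that contain a harmonic map. The main result is that, for every conformal structure of genus $g\ge2$, each degree $|d|\le g-1$ is represented by infinitely many harmonic maps that are neither holomorphic nor antiholomorphic. With the theorem of Eells and Wood, it follows that a class contains no harmonic map exactly when $g$ is odd, $|d|=g$ and $\Sigma$ is a double cover of the sphere. The maps are glued from rational maps of large degree along necks of bounded modulus, so that the conformal structure does not have to degenerate.
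\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed Riemann surface of genus $g$ and let $\Sph$ be the round sphere. Harmonic maps are the critical points of the Dirichlet energy
\[
E(u)\coloneqq\int_\Sigma|\nabla u|^2\,dvol_\Sigma,\qquad u:\Sigma\to\Sph .
\]
The homotopy class of $u$ is its degree $d$, and the basic existence problem asks which classes contain a critical point. Minimization does not solve it. The infimum of $E$ in degree $d$ is $8\pi|d|$, and only holomorphic or antiholomorphic maps attain it. A general surface has no such map when $0<|d|<g/2+1$.

Sacks and Uhlenbeck \cite{SU} replaced $E$ by the energies $\int_\Sigma(1+|\nabla u|^2)^{p/2}$, $p>2$, which have critical points in every class. For sphere targets the limit $p\to2$ is by now well understood. Li and Zhu \cite{LZ} proved the energy identity and the absence of necks. Da Lio, Rivi\`ere and Schlagenhauf \cite{DRS}, following the method of \cite{DGR}, proved that Morse index plus nullity is upper semicontinuous, and this was extended to homogeneous targets in \cite{Sc}. One aim of such index estimates is to find infinitely many critical points. However, none of these results keeps the limit in its homotopy class, because bubbles can carry the degree away. See \cite{Sh} for this phenomenon in degree one.

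Eells and Wood \cite{EW} showed that a harmonic map $\Sigma\to\Sph$ with $|d|\ge g$ is holomorphic or antiholomorphic. In particular a torus has no harmonic map of degree one. In the remaining range $|d|\le g-1$, Lemaire \cite{Le} found non-holomorphic harmonic maps for special conformal structures with reflection symmetries; see also \cite{EL}. To our knowledge, existence for an arbitrary conformal structure has remained open. We settle it.

\begin{theorem}\label{main}
Let $\Sigma$ be any closed Riemann surface of genus $g\ge2$ and let $|d|\le g-1$. There are harmonic maps $\Sigma\to\Sph$ of degree $d$ and arbitrarily large energy that are neither holomorphic nor antiholomorphic. Their normalized Hopf differentials are dense in the unit sphere of the space of holomorphic quadratic differentials on $\Sigma$.
\end{theorem}

This gives the complete answer to the homotopy problem.

\begin{theorem}\label{classif}
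Let $\Sigma$ be a closed Riemann surface of genus $g\ge 0$ and let $d\in\Z$. There is a harmonic map $\Sigma\to\Sph$ of degree $d$, unless $g$ is odd, $|d|=g$ and $\Sigma$ is a torus or is hyperelliptic. In these cases there is none.
\end{theorem}

When $|d|=g-1$, one of $\partial u$ and $\bar\partial u$ has no zeros, by the count of zeros in \cite{EW}. By Kenmotsu's representation \cite{Ke}, the universal cover of every closed Riemann surface of genus $g\geq2$ therefore has unbranched conformal immersions into $\R^3$ of constant nonzero mean curvature, on which the deck group acts by translations.

Let us explain the strategy. We cut $\Sigma$ into $2g-2$ pairs of pants. On each of them we place a rational map with three critical points of very high order, or its complex conjugate. Such a map is exponentially close to a constant near each boundary curve. Hence a holomorphic piece and an antiholomorphic piece interact weakly across a neck of \emph{fixed} modulus. The large parameter is the winding number of the neck, and not its modulus as in bubbling. The winding numbers cancel in the total degree. What remains is $-\frac12$ for each holomorphic pair of pants and $+\frac12$ for each antiholomorphic one, which produces exactly the range $|d|\le g-1$.

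Two finite-dimensional obstructions arise. The forces between the pieces must balance, and we achieve this with a rigid polyhedron. The glued surface must also be $\Sigma$ itself, although the winding numbers are integers. We achieve this by varying the Hopf differential, using a pants decomposition by very long curves.

Gluing along a balanced graph goes back to Kapouleas \cite{Ka}. The use of large grafting to approach an arbitrary conformal structure is close in spirit to Gupta \cite{Gu}. Solutions of the Liouville equation that concentrate along a curve appear in \cite{KPV}, and the form $\cB_q$ below is Forni's \cite{Fo}.

Section \ref{S:prel} collects the tools. Section \ref{S:bal} chooses the pants decomposition and Section \ref{S:model} builds the pieces. Section \ref{S:neck} treats the necks, and Section \ref{S:proof} proves the theorems. Three auxiliary results are proved in the Appendix.

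\section{Preliminary definitions and results}\label{S:prel}

\subsection{Harmonic maps}

A \emph{unitary chart} at $p\in\Sph$ is an oriented stereographic coordinate $w$ with $w(p)=0$. We scale the metric to be $\rho|dw|^2$, with $\rho=(1+|w|^2)^{-2}$. For a map $u$ and a conformal coordinate $z=x+iy$ we write $\bar u_z=\partial_z\bar u$ and
\[
\tau(u)\coloneqq u_{z\bar z}-\frac{2\bar u\,u_zu_{\bar z}}{1+|u|^2},\qquad \Hopf(u)\coloneqq\rho(u)\,u_z\bar u_z\,dz^2 .
\]
The map is harmonic when $\tau(u)=0$. The Hopf differential $\Hopf(u)$ is the $(2,0)$-part of the pulled back metric, and
\begin{equation}\label{dbarhopf}
\partial_{\bar z}(\rho\, u_z\bar u_z)=\rho\,(\tau\bar u_z+\bar\tau u_z).
\end{equation}

\begin{lemma}\label{reg}
Let $u$ be continuous on a disc, and $C^{1,1/2}$ up to the boundary on each side of a $C^{1,1/2}$ arc. Suppose that $|u_{\bar z}|<|u_z|$ on both closed sides, or that the reverse inequality holds on both. If $\Hopf(u)$ agrees off the arc with a holomorphic quadratic differential, then $u$ is smooth and harmonic.
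\end{lemma}

\begin{proof}
We may assume $|u_{\bar z}|<|u_z|$. Then $u_{\bar z}=c/\overline{u_z}$, where $c$ is a smooth function of $(z,u)$. Let $a,a'$ be the one-sided values of $u_z$ at a point of the arc. The tangential derivatives agree, so $|a-a'|=|c|\,|a-a'|/|aa'|$. Since $|c|<|aa'|$, we get $a=a'$. Thus $u$ is a $C^{1,1/2}$ solution of an elliptic first order equation. It is smooth by difference quotients and Schauder estimates, and \eqref{dbarhopf} gives $\tau=0$.
\end{proof}

For a holomorphic vector field $X(w)\partial_w$ on $\Sph$ put $\vartheta_X\coloneqq\rho(u)X(u)\bar u_z\,dz$. Differentiating gives
\begin{equation}\label{cons}
d\vartheta_X=2i\rho\,\big(X\bar\tau+|u_{\bar z}|^2DX\big)\,dx\wedge dy,\qquad DX\coloneqq X'+X\rho_w/\rho .
\end{equation}
The Killing fields are $X=c+i\varkappa w+\bar cw^2$, with $c\in\C$ and $\varkappa\in\R$. For them $DX$ is imaginary, and we obtain the conservation law
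\begin{equation}\label{noether}
d\im\vartheta_X=2\rho\,\re(X\bar\tau)\,dx\wedge dy .
\end{equation}
For a Killing field, replacing $(u,X)$ by $(\bar u,\bar X)$ changes $\im\vartheta_X$ by the pullback of $\im(\rho X d\bar w)$. This form is exact, so the periods do not change.

\subsection{Quadratic differentials}

From now on $g\ge2$. Let $\cQ$ be the space of holomorphic quadratic differentials on $\Sigma$, with the norm $\|q\|=\int_\Sigma|q|$. In a flat coordinate $\zeta=s+i\theta$ we have $q=d\zeta^2$. The vertical foliation has the leaves $s=\mathrm{const}$ and the measure $|ds|$. We use the following classical facts.

\begin{itemize}
\item[(F1)] The vertical foliation defines a homeomorphism from $\cQ$ onto the space $\mathcal{MF}$ of measured foliations \cite{HM}. If it is a weighted multicurve $\sum h_e\gamma_e$, then $\Sigma$ is a union of flat cylinders with cores $\gamma_e$ and heights $h_e$. Their circumferences are the intersection numbers of the $\gamma_e$ with the horizontal foliation.
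\item[(F2)] The mapping class group acts minimally on $\mathcal{PMF}$. A pseudo-Anosov class $\phi$ has two uniquely ergodic fixed points $\mathfrak F_\pm$, and $\phi^{\pm n}\to\mathfrak F_\pm$ locally uniformly off $\mathfrak F_\mp$ \cite{FLP,Iv}.
\item[(F3)] Near a differential with simple zeros, the periods of $\sqrt q$ on the anti-invariant homology of its double cover are local coordinates on the space of marked pairs $(X,q)$ \cite{HM}.
\item[(F4)] Teichm\"uller space has a holomorphic chart $\Te$ at $\Sigma$, with values in $\cQ^*$ and $\Te(\Sigma)=0$, whose derivative at $\Sigma$ is the pairing $\int\mu\alpha$ of Beltrami coefficients with quadratic differentials \cite{Ah}.
\end{itemize}

For $q\in\cQ$ with simple zeros we define the symmetric bilinear form
\[
\cB_q(\alpha,\beta)\coloneqq\int_\Sigma\frac{\alpha}{q}\,\frac{\beta}{q}\,|q|,\qquad\alpha,\beta\in\cQ .
\]

\begin{proposition}\label{nondeg}
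On every $\Sigma$, the form $\cB_q$ is nondegenerate for $q$ in an open dense subset of $\cQ$.
\end{proposition}

The proof is in Appendix \ref{A:nondeg}.

\section{The balanced configuration}\label{S:bal}

In this section we fix the combinatorics of the construction and realize it on $\Sigma$.

\subsection{A rigid polyhedron}

Start from the triangulation of the sphere with three vertices and two faces. Repeat $g-2$ times the insertion of a new vertex in a face, joined to its three corners. The resulting triangulation $T$ has $g+1$ vertices, $3g-3$ edges and $2g-2$ faces.

Place the vertices in $\R^3$ with no three on a line and no four in a plane. Each new vertex is attached by three independent edges. By induction, every infinitesimal motion preserving the edge lengths is therefore rigid. Since $3(g+1)-6=3g-3$, the edge lengths define a submersion. Its image is an open cone $\mathcal L\subset\R_+^{3g-3}$, on which all faces satisfy the strict triangle inequalities.

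Give $g-1-d$ faces the sign $\sigma_v=+1$ and the other $g-1+d$ the sign $\sigma_v=-1$. In the dual graph, \emph{divide} each edge whose ends have the same sign, by inserting a bivalent vertex of the opposite sign. Call the result $\Gamma$. Each edge $e$ of $\Gamma$ joins a positive vertex $e^+$ to a negative vertex $e^-$. Both halves of a divided edge inherit its length $\ell_e$.

Let $\kappa=(\kappa_e)$ be complex numbers that agree on the two halves of each divided edge. For distinct edges $e,e'$ at a vertex $v$ put
\[
k^v_{ee'}\coloneqq\tfrac12(\kappa_e+\kappa_{e'}-\kappa_{e''})\ \text{ if $v$ has a third edge $e''$},\qquad k^v_{ee'}\coloneqq\kappa_e\ \text{ otherwise}.
\]
A \emph{configuration} $p$ assigns a point $p_e\in\Sph$ to each edge of $\Gamma$, the points at each vertex being distinct. Let $w_{e'}$ be the coordinate of $p_{e'}$ in a unitary chart at $p_e$. The \emph{force} on $e$ is the tangent vector at $p_e$ given by
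\begin{equation}\label{force}
Z_e(p,\kappa)\coloneqq\sum_{e'\ne e\text{ at }e^+}\frac{\overline{k^{e^+}_{ee'}}}{\bar w_{e'}}+\sum_{e'\neq e\text{ at }e^-}\frac{k^{e^-}_{ee'}}{\bar w_{e'}} .
\end{equation}

Given a polyhedron with edge lengths $\ell\in\mathcal L$, orient the boundaries of its faces coherently. For $e$ at a face $v$, let $p^0_e$ be $\sigma_v$ times the unit vector along the corresponding side of $v$. Adjacent faces run through their common side in opposite directions. So $p^0$ is well defined, it is antipodal at the bivalent vertices, and
\begin{equation}\label{closed}
\textstyle\sum_{e\text{ at }v}\ell_ep_e^0=0\qquad\text{for every }v .
\end{equation}

\begin{lemma}\label{hess}
We have $Z(p^0,z\ell)=0$ for all $z\in\C$. The derivative $D_pZ(p^0,\ell)$ is symmetric, and its kernel is the tangent space to the $SO(3)$-orbit of $p^0$.
\end{lemma}

\begin{proof}
Put $\mathcal W_v=\sum k^v_{ee'}\log|p_e-p_{e'}|^2$, summed over the pairs at $v$, with $\kappa=\ell$. The two sums in \eqref{force} are the derivatives $-\partial\mathcal W_{e^\pm}/\partial\bar w$ at $p_e$.

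If $v$ is bivalent, $\mathcal W_v$ is maximal on antipodal pairs and nondegenerate transversally to them. If $v$ is trivalent, every triple near $p^0$ is the image of the triple at $p^0$ under a conformal dilation with a small vector $a\in\R^3$, followed by a rotation. By \eqref{closed}, this changes $\mathcal W_v$ by
\[
-\sum_e\ell_e\log\Big(\cosh|a|+\frac{\sinh|a|}{|a|}\langle a,p^0_e\rangle\Big)=-\frac12\sum_e\ell_e\big(|a|^2-\langle a,p^0_e\rangle^2\big)+O(|a|^3).
\]
The quadratic term is negative definite. Thus each $\mathcal W_v$ is critical at $p^0$, so each sum in \eqref{force} vanishes separately. This gives the first assertion.

All the Hessians are nonpositive. Hence a vector in the kernel of their sum rotates each triple and keeps the pairs antipodal. It moves the sides of the polyhedron without changing their lengths and keeps each face closed. As $T$ is simply connected, it comes from a motion of the vertices, which must be rigid.
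\end{proof}

We choose the unitary chart at $p_e$ smoothly in $p_e$. We regard $p-p^0$ and $Z$ as vectors in $\bigoplus_eT_{p^0_e}\Sph$. Let $\Pi$ be the orthogonal projection onto the complement $\mathcal S$ of the tangent space to the orbit. By Lemma \ref{hess}, the map $H\coloneqq\Pi D_pZ(p^0,\ell)|_{\mathcal S}$ is invertible.

\subsection{Long cylinders on $\Sigma$}

Let $h_e^0=2$ for the undivided edges of the dual graph of $T$, and $h^0_e=4$ for the divided ones.

\begin{proposition}\label{JS}
Let $\mathcal O$ be a nonempty open subset of the unit sphere of $\cQ$. There are $q_n\in\cQ$ with $R_n^2\coloneqq\|q_n\|\to\infty$ such that:
\begin{itemize}
\item[(i)] $q_n/R_n^2\to q_\infty\in\mathcal O$, where $q_\infty$ has simple zeros and a uniquely ergodic vertical foliation, and $\cB_{q_\infty}$ is nondegenerate;
\item[(ii)] the vertical foliation of $q_n$ consists of cylinders of heights $h^0_e$ around a pants decomposition whose graph is dual to $T$;
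\item[(iii)] the circumferences $\ell^n$ of these cylinders satisfy $\ell^n/R_n^2\to\ell^\infty\in\mathcal L$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{nondeg} we may assume that every $q\in\mathcal O$ has simple zeros and nondegenerate $\cB_q$. By (F1) and (F2) there is a pseudo-Anosov class $\phi$ whose attracting point $\mathfrak F_+$ is the vertical foliation of some $q_\infty\in\mathcal O$.

Take a pants decomposition $(\gamma_e)$ with the required graph. The foliations $\mathfrak F$ with $(i(\gamma_e,\mathfrak F))_e\in\mathcal L$ form a nonempty open subset of $\mathcal{PMF}$. By minimality we can move $(\gamma_e)$ by a mapping class so that this set contains $\mathfrak F_-$.

Let $q_n$ have the vertical foliation $\sum h^0_e\,\phi^n\gamma_e$. Then $R_n\to\infty$, and (i) and (ii) hold. The horizontal foliations $\mathfrak H_n$ converge projectively to that of $q_\infty$, which is not $\mathfrak F_+$. Hence $\phi^{-n}\mathfrak H_n\to\mathfrak F_-$ projectively. Since $\ell^n_e=i(\gamma_e,\phi^{-n}\mathfrak H_n)$ and $R_n^2=\sum h^0_e\ell^n_e$, we get (iii).
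\end{proof}

We take $n$ large and write $q,R,\ell$ for $q_n,R_n,\ell^n$. We choose the configurations $p^0$ for $\ell^n$ so that they converge as $n\to\infty$. The letter $C$ denotes constants independent of $n$. In particular
\begin{equation}\label{inverses}
\|\cB_q^{-1}\|\le CR^2,\qquad\|H^{-1}\|\le CR^{-2}.
\end{equation}

By the triangle inequalities, the critical graph of $q$ in each pair of pants is a theta graph $\Theta_v$. For a bivalent vertex $v$, let $\Theta_v$ be the middle circle of the corresponding cylinder of height $4$. The complement of the $\Theta_v$ consists of cylinders
\[
C_e=\{\zeta=s+i\theta\ ;\ |s|<1,\ \theta\in\R/\ell_e\Z\},
\]
one for each edge of $\Gamma$, with $\Theta_{e^+}$ at $s=-1$ and $\Theta_{e^-}$ at $s=1$. The \emph{necks} are $N_e\coloneqq\{|s|\le\frac14\}$. We denote their union by $N$.

\begin{lemma}\label{long}
Fix $K>0$. There are $\varepsilon_n\to0$, with $\varepsilon_n\geq 1/R$, such that the following holds for large $n$, $\|\beta\|\le KR$ and $\|\alpha\|\le1$.
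\begin{itemize}
\item[(i)] $|\beta/q|\le CKR^{-1/3}$ on $N$.
\item[(ii)] $\displaystyle\Big|\sum_e\int_{s=0}\log\Big(1+\frac\beta q\Big)\frac\alpha q\,d\theta-\frac12\cB_q(\beta,\alpha)\Big|\le CK^2R^{-2}\log R$.
\item[(iii)] Put $\kappa_e(\beta)\coloneqq\int_{s=0}(1+\beta/q)\,d\theta$. There is $z\in\C$ with $|z-1|\le K/R$ such that $|\kappa_e(\beta)/\ell_e-z|\le\varepsilon_nK/R$ for all $e$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta$ be the distance to the zeros of $q$ in the metric $|q|$. The zeros of $q_\infty$ are simple, so $|\alpha/q|\le C\|\alpha\|R^{-2}(R/\delta)^{2/3}$ for all $\alpha\in\cQ$. On $N$ we have $\delta\ge\frac34$, which gives (i).

The integral of a holomorphic function over a circle $s=\mathrm{const}$ does not depend on $s$. Averaging over $|s|<1$ shows that the part of the sum in (ii) which is linear in $\beta$ equals $\frac12\cB_q(\beta,\alpha)$. Averaging over $|s|\le\frac14$ bounds the remainder by
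\[
C\int_N\Big|\frac\beta q\Big|^2\Big|\frac\alpha q\Big|\,|q|\le\frac{CK^2}{R^2}\int_{\delta\ge3/4}\frac{|q|}{\delta^2}\le CK^2R^{-2}\log R .
\]

The number $\kappa_e/\ell_e-1$ is the mean of $\beta/q$ over the whole cylinder of $q$ containing $C_e$. By Proposition \ref{JS}(iii), the normalized area measure of this cylinder has bounded density with respect to $|q|/R^2$. The density is constant along vertical leaves. Every weak-$*$ limit of it as $n\to\infty$ is therefore invariant along the vertical foliation of $q_\infty$, and so equals $1$ by unique ergodicity. Moreover $\beta\bar q/|q|\to\beta\bar q_\infty/|q_\infty|$ in $L^1$, uniformly for $\|\beta\|\le1$. This proves (iii), with $z=1+R^{-2}\int_\Sigma\beta\bar q/|q|$.
\end{proof}

\section{The holomorphic and antiholomorphic pieces}\label{S:model}

We now introduce a second large parameter $t$ and construct the maps that will be glued. From here on $o(\cdot)$ and $O(\cdot)$ refer to $t\to\infty$ \emph{with $n$ fixed}.

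Attach half-infinite cylinders to a theta graph with circumferences $2\pi m_i/t$. The result is $\hat\C\setminus\{0,1,\infty\}$ with the differential $t^{-2}\omega_m$, where
\[
\omega_m\coloneqq\frac{m_1^2(1-x)+m_2^2x-m_3^2x(1-x)}{x^2(1-x)^2}\,dx^2 ,
\]
because a quadratic differential with three double poles is determined by its leading coefficients. Let $\zeta_i$ be the flat coordinate on the $i$-th cylinder, with $\re\zeta_i>0$ and with origin at the zero of $\omega_m$ in the upper half-plane. Put $x_1=x$, $x_2=1-x$ and $x_3=1/x$.

\begin{lemma}\label{WKB}
Let $m_1,m_2,m_3$ be odd integers such that $m/t$ converges to a triple satisfying the strict triangle inequalities. For large $t$ there is a rational map $f$ of degree $\frac12(m_1+m_2+m_3-1)$ that fixes $0,1,\infty$ with local degrees $m_i$ and has no other critical point. There are absolute constants $c_i\neq0$ such that
\[
x_i\circ f=c_i\,e^{-t\zeta_i}(1+o(1))\qquad\text{locally uniformly on }\{\re\zeta_i>0\}.
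\]
\end{lemma}

The proof is in Appendix \ref{A:WKB}.

\begin{proposition}\label{model}
For large $t$ there is a marked Riemann surface $X_t$ with a quadratic differential $q_t$ having the same cylinder structure as $q$, such that $(X_t,q_t)\to(\Sigma,q)$ and
\begin{equation}\label{round}
t\,\|\Te(X_t)\|\le C_1/R ,
\end{equation}
where $C_1$ is independent of $n$ and $t$. The circumferences are $\ell^t_e=2\pi m_e/t$ with $m_e$ odd.

For $p$ near $p^0$ and each vertex $v$ there is a local diffeomorphism $U_v$ into $\Sph$, defined on $\Theta_v$ and the adjacent cylinders, and depending smoothly on $p$. It is holomorphic if $\sigma_v=1$ and antiholomorphic otherwise. After a translation of $\zeta$ by $O(1/t)$, we have in the chart at $p_e$, locally uniformly on $C_e$,
\begin{equation}\label{tails}
U_{e^+}=A_e^+e^{-t(1+\zeta)}(1+o(1)),\qquad\overline{U_{e^-}}=A_e^-e^{-t(1-\zeta)}(1+o(1)),
\end{equation}
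where $|A^\pm_e-1|\le C|p-p^0|$. If $0<\delta<\delta'<1$, then within distance $\delta$ of $\Theta_v$
\begin{equation}\label{lower}
\big\|\,|dU_v|^{-1}\big\|_{C^1}=O(e^{t\delta'}).
\end{equation}
\end{proposition}

\begin{proof}
For trivalent $v$ we take $U_v=M_v\circ f$, with $f$ from Lemma \ref{WKB}. Here $M_v$ is the M\"obius map, or the anti-M\"obius map, that sends $0,1,\infty$ to the three points $p_e$. For bivalent $v$ we take $U_v=M_v\circ e^{-t\zeta'}$. Here $\zeta'$ is a flat coordinate vanishing at a point of $\Theta_v$, and $M_v$ is a smooth choice of such a map sending $0,\infty$ to the two points $p_e$. It remains to choose the flat surface.

On an undivided cylinder, the coordinates of Lemma \ref{WKB} taken from the two ends add up to $h_e+i\theta_e$, where $h_e$ is the height and $\theta_e$ the twist. At $p=p^0$, each of $U_{e^+}$ and $\overline{U_{e^-}}$ is asymptotic to a constant times the exponential from its own end. So \eqref{tails} holds with $A^\pm_e(p^0)=1$, after a translation of $\zeta$, provided that
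\begin{equation}\label{match}
t(h_e+i\theta_e)\equiv t\,h_e^0+y_e\pmod{2\pi i}.
\end{equation}
Here $e^{y_e}$ is the product of the two constants, and does not depend on $t$. On a divided cylinder we position $\zeta'$ so that the first half is matched. We then get \eqref{match} again, with a product of four constants. The bound on $A^\pm_e$ follows from the smooth dependence of $M_v$ on $p$.

By (F1) there is a differential $q'$ on $\Sigma$ with the same core curves and heights $h_e^0+\re y_e/t$, and $q'\to q$. We now change the imaginary parts of the periods of $t\sqrt{q'}$ and keep the real parts. This keeps the heights. The imaginary parts depend linearly and bijectively on $(t\ell_e,t\theta_e)_e$. The numbers $2\ell_e$ and $2\theta_e$ are themselves imaginary parts of periods of integral anti-invariant classes.

We require $t\ell_e\in2\pi+4\pi\Z$ and $t\theta_e\in\im y_e+2\pi\Z$. In the period coordinates at $q_\infty$, the set of solutions thus contains a translate of $8\pi\Z^{6g-6}$. So we can meet the requirements by a change of size at most $C$, \emph{independently of $n$}. This defines $(X_t,q_t)$. The periods of the normalized differential $q'/R^2$ have moved by at most $C/(tR)$. Now (F3), applied near $q_\infty$, gives \eqref{round}.

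Finally, let $f$ be a locally univalent meromorphic function. Then $(1+|f|^2)/|f'|=|\eta_1|^2+|\eta_2|^2$, where $(\eta_1,\eta_2)=(f,1)/\sqrt{f'}$ is locally holomorphic. So $|dU_v|^{-1}$ is subharmonic in the coordinate $x$, or in $\zeta'$. The maximum principle, \eqref{tails} and Cauchy's estimates give \eqref{lower}.
\end{proof}

\section{Pointwise control in the neck regions}\label{S:neck}

The aim of this section is to solve the harmonic map equation on a neck with nearly prescribed Hopf differential, up to a force supported in the middle. We work on $N_e\subset X_t$, in the chart at $p_e$. The symbol $\lesssim$ means inequality up to a constant times a fixed power of $t$.

Fix a smooth function $\chi(s)$ equal to $0$ for $s\le-\frac18$ and to $1$ for $s\ge\frac18$. Put $\psi\coloneqq\frac12(s\chi)''$, so that $\int\psi\,ds=\frac12$.

Let $Q$ be holomorphic inside $N_e$ and bounded in $C^{0,1/2}(N_e)$, with $|Q-1|\le\frac12$. Write $\log Q=\Lambda_++\Lambda_-$. Here $\Lambda_+$ contains the modes $e^{\nu_j\zeta}$, $\nu_j=2\pi j/\ell^t_e$, with $j\ge0$, and $\Lambda_-$ those with $j<0$.

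\begin{proposition}\label{neck}
For large $t$ there are $u\in C^{1,1/2}(N_e)$ and $\lambda_e\in\C$, depending continuously on $Q$, such that, uniformly in $Q$:
\begin{itemize}
\item[(i)] $\tau(u)=\lambda_e\psi(s)$ and $|u|=o(1)$;
\item[(ii)] $\Hopf(u)=-t^2e^{-2t}(Q+E_e)\,d\zeta^2$, where $E_e=o(1)$ in $C^{0,1/2}(N_e)$;
\item[(iii)] $u=e^{-t(1+\zeta)}(e^{\Lambda_+}+o(1))$ on $s=-\frac14$ and $\bar u=e^{-t(1-\zeta)}(e^{\Lambda_-}+o(1))$ on $s=\frac14$, with errors in $C^{1,1/2}$;
\item[(iv)] $|u_{\bar\zeta}|<|u_\zeta|$ on $s=-\frac14$, and $|u_{\bar\zeta}|>|u_\zeta|$ on $s=\frac14$.
\end{itemize}
\end{proposition}

\begin{proof}
Put
\[
F_1\coloneqq-t\,e^{-t(1+\zeta)+\Lambda_+},\qquad G_1\coloneqq t\,e^{-t(1-\zeta)+\Lambda_-},\qquad\text{so that }F_1G_1=-t^2e^{-2t}Q .
\]
Let $b_+$ and $\bar b_-$ be the means of $F_1$ and $G_1$ over the circles $s=\mathrm{const}$. Computing them at $s=\frac14$ and $s=-\frac14$ respectively gives $|b_\pm|\lesssim e^{-5t/4}$. Let $F$ and $G$ be the primitives of $F_1-b_+$ and $G_1-\bar b_-$ with mean zero. Set
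\[
\lambda_e\coloneqq b_+-b_-,\qquad u_0\coloneqq F+\bar G+2s\,(b_-+\lambda_e\chi).
\]
Then $\partial_\zeta\partial_{\bar\zeta}u_0=\lambda_e\psi$ and $\|u_0\|_{C^{1,1/2}}\lesssim e^{-3t/4}$.

For $s\ge\frac18$ we have $\partial_\zeta u_0=F_1$ exactly. For $s\le\frac18$ the difference is $\lesssim e^{-5t/4}$, while $1/F_1\lesssim e^{9t/8}$. The same holds for $\partial_\zeta\bar u_0$ and $G_1$, with $s$ reversed. So in both cases the relative error is $\lesssim e^{-t/8}$ in $C^{0,1/2}$.

We look for $u=u_0+v$ with
\[
v_{\zeta\bar\zeta}=\frac{2\bar u\,u_\zeta u_{\bar\zeta}}{1+|u|^2}\ \text{ in }N_e,\qquad v=0\ \text{ on }\partial N_e .
\]
The right side is cubic. The contraction principle gives a unique solution with $\|v\|_{C^{1,1/2}}\le e^{-2t}$, and in fact $\|v\|_{C^{1,1/2}}\lesssim e^{-9t/4}$. Since $1/F_1,\,1/G_1\lesssim e^{5t/4}$, we obtain
\[
u_\zeta=F_1(1+o(1)),\qquad\bar u_\zeta=G_1(1+o(1))\qquad\text{in }C^{0,1/2}(N_e).
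\]
This proves (i), (ii) and (iv).

For (iii), expand $e^{\Lambda_+}=\sum_{j\ge0}a_je^{\nu_j\zeta}$, where $|a_j|=O(e^{-\nu_j/4})$. Since $t=\nu_{m_e}$,
\[
e^{t(1+\zeta)}F=\sum_{j\ne m_e}\frac{t}{t-\nu_j}\,a_je^{\nu_j\zeta}.
\]
On $s=-\frac14$ this equals $e^{\Lambda_+}+O(1/t)$, with all derivatives. The other terms of $u$ are $\lesssim e^{-5t/4}$ there, which is negligible against $e^{-3t/4}$. The circle $s=\frac14$ is symmetric.
\end{proof}

\section{Existence of the harmonic maps}\label{S:proof}

We now glue the pieces to the necks. One application of Schauder's fixed point theorem will determine the Hopf differential, the conformal structure and the configuration together. The constants are chosen in the order $K$, $n$, $t$.

\subsection{The glued map and its conformal structure}

For $\beta\in\cQ$ choose a holomorphic quadratic differential $\beta_t$ on $X_t$, linear in $\beta$, with $\beta_t\to\beta$. Let $\Omega$ be the closure of $X_t\setminus N$. It has one component $\Omega_v$ for each vertex. Put $r\coloneqq\varepsilon_n^{1/2}/R$.

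Let $\mathcal K$ be the set of quadruples $(\beta,p,Q^\flat,S^\flat)$ with
\[
\|\beta\|\le KR,\qquad p-p^0\in\mathcal S,\quad|p-p^0|\le r,\qquad\|Q^\flat\|_{C^{0,1/2}(N)}\le R^{-2},\qquad\|S^\flat\|_{C^{0,1/2}(\Omega)}\le R^{-2}.
\]
Here $Q^\flat$ is a function holomorphic inside $N$, and $S^\flat$ is a real symmetric $2$-tensor on $\Omega$. The set $\mathcal K$ is convex, and compact for uniform convergence. All estimates below are uniform on $\mathcal K$. Put
\[
Q\coloneqq1+\beta_t/q_t+Q^\flat,\qquad S\coloneqq\re(q_t+\beta_t)+S^\flat .
\]
By Lemma \ref{long}(i) we have $|Q-1|\le\frac12$. We define $u$ on $N$ by Proposition \ref{neck}.

By \eqref{tails} and Proposition \ref{neck}(iii), on the circles $s=\mp\frac14$ we can write $u(\zeta)=U_{e^\pm}(\zeta+Y/t)$, where, in $C^{1,1/2}$,
\begin{equation}\label{Y}
Y=\log A^+_e-\Lambda_++o(1)\ \text{ on }s=-\tfrac14,\qquad Y=\Lambda_--\log A_e^-+o(1)\ \text{ on }s=\tfrac14 .
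\end{equation}
Extend $Y$ to $\Omega$ by multiplying it with a fixed cutoff function of $s$ supported in $|s|<\frac12$. Put
\[
\Xi(\zeta)\coloneqq\zeta+Y/t,\qquad u\coloneqq U_v\circ\Xi\quad\text{on }\Omega_v .
\]
Then $u$ is continuous on $X_t$ and piecewise $C^{1,1/2}$.

We define a new conformal structure $J$. On $N$ it is that of $X_t$. On $\Omega$ it is the conformal class of
\begin{equation}\label{J}
u^*(\rho|dw|^2)+2t^2e^{-2t}S .
\end{equation}
The set $\Omega_v$ lies within distance $\frac34+O(1/t)$ of $\Theta_v$. By \eqref{lower} with $\delta'=\frac45$, the second term of \eqref{J} is $O(e^{-t/4})$ relative to the first, in $C^{0,1/2}$. So the Beltrami coefficient $\mu$ of $J$ satisfies
\begin{equation}\label{mu}
\mu=0\ \text{ on }N,\qquad\mu=t^{-1}\partial_{\bar\zeta}Y+o(1/t)\ \text{ in }C^{0,1/2}(\Omega).
\end{equation}
Moreover $|\bar\partial_Ju|<|\partial_Ju|$ on the positive components of $\Omega$, and the reverse holds on the negative ones.

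\begin{lemma}\label{teich}
Put $\mathcal T\coloneqq t\,\Te(X_t,J)\in\cQ^*$. For fixed $K$, large $n$ and large $t$,
\[
\big\|\mathcal T+\tfrac14\cB_q(\beta,\cdot)\big\|\le2C_1/R .
\]
\end{lemma}

\begin{proof}
Let $\|\alpha\|\le1$. We use (F4), \eqref{mu}, Stokes' theorem and \eqref{Y}. The boundary integrands are holomorphic up to $o(1)$, so we can move both circles to $s=0$. This gives
\[
\mathcal T(\alpha)=t\,\Te(X_t)(\alpha)+\frac12\sum_e\int_{s=0}\big(\log(A^+_eA^-_e)-\log Q\big)\frac\alpha q\,d\theta+o(1).
\]
The first term is at most $C_1/R$ by \eqref{round}. Averaging over $s$ shows that the $A_e^\pm$ contribute at most $Cr$, and that $Q^\flat$ contributes at most $CR^{-2}$. By Lemma \ref{long}(ii), the rest is $-\frac14\cB_q(\beta,\alpha)$, up to $CK^2R^{-2}\log R$. Multiplied by $R$, these three errors tend to $0$ as $n\to\infty$.
\end{proof}

\subsection{The fixed point}

By Proposition \ref{neck}(i) and (ii), the function $E_e$ is holomorphic for $|s|>\frac18$. Let $\chi_1(s)$ be a cutoff function equal to $1$ for $|s|\le\frac18$ and supported in $|s|<\frac14$.

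Lemma \ref{linear} provides a quadratic differential $\check q$ for the structure $J$. It solves $\bar\partial\check q=-E_e\,\bar\partial\chi_1\,d\zeta^2$ on each $N_e$, is holomorphic elsewhere, and agrees with $q_t+\beta_t$ at $3g-3$ fixed points of $N$. Put $\hat q\coloneqq\check q+\sum_e\chi_1E_e\,d\zeta^2$. Then:
\begin{itemize}
\item $\hat q$ is $J$-holomorphic outside the sets $\{|s|\le\frac18\}$;
\item $\hat q/q_t-E_e$ is holomorphic inside $N_e$;
\item $\hat q=q_t+\beta_t+o(1)$ in $C^{0,1/2}(N)$ and in $C^{0,1/2}(\Omega)$.
\end{itemize}

Put $\hat\lambda_e\coloneqq-\ell_e^te^{2t}\lambda_e/(2t)$ and $Z\coloneqq Z(p,\kappa(\beta))$. We use the truncation $[\xi]\coloneqq\xi/\max(1,|\xi|)$. Define a new quadruple by
\begin{align*}
\beta_{\rm new}&\coloneqq\beta+4\,\cB_q^{-1}\mathcal T, &
p_{\rm new}&\coloneqq p-H^{-1}\Pi\big(Z+[\hat\lambda-Z]\big),\\
Q^\flat_{\rm new}&\coloneqq\hat q/q_t-E_e-1-\beta_t/q_t, &
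S^\flat_{\rm new}&\coloneqq\re(\hat q-q_t-\beta_t).
\end{align*}

\begin{lemma}\label{fixed}
For suitable $K$, large $n$ and all large $t$, this map has a fixed point in $\mathcal K$.
\end{lemma}

\begin{proof}
By Lemma \ref{teich} and \eqref{inverses} we have $\|\beta_{\rm new}\|\le CC_1R$. We fix $K\coloneqq CC_1$.

Recall that $Z$ is smooth in $p$ and real linear in $\kappa$. Lemmas \ref{hess} and \ref{long}(iii) give
\[
|\Pi Z-H(p-p^0)|\le CR^2\big(r^2+rK/R+\varepsilon_nK/R\big).
\]
Hence $|p_{\rm new}-p^0|\le C(r^2+rK/R+\varepsilon_nK/R+R^{-2})$, which is at most $r$ for large $n$. We now fix $n$. The quantities $Q^\flat_{\rm new}$ and $S^\flat_{\rm new}$ are $o(1)$, and $Q^\flat_{\rm new}$ is holomorphic. So $\mathcal K$ is mapped into itself for large $t$.

Each step of the construction is the unique solution of a problem with H\"older bounds that are uniform on $\mathcal K$. If the data converge uniformly, then by the Arzel\`a--Ascoli theorem the solutions converge to the solution for the limiting data. So the map is continuous, and Schauder's theorem applies.
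\end{proof}

At a fixed point we have $\mathcal T=0$, so $(X_t,J)$ is conformally equivalent to $\Sigma$. On $N$ we have $\hat q/q_t=Q+E_e$. On $\Omega$ we have $S=\re\hat q$, and the metric \eqref{J} has no $(2,0)$-part. In both cases
\begin{equation}\label{hopfis}
\Hopf(u)=-t^2e^{-2t}\hat q .
\end{equation}
We apply Lemma \ref{reg} in conformal coordinates for $J$, using Proposition \ref{neck}(iv) along $\partial N$. It shows that $u$ is smooth, and that $\tau(u)$ vanishes except for the terms $\lambda_e\psi$ in the necks.

\subsection{The forces vanish}

\begin{lemma}\label{lambda}
At a fixed point, $\lambda_e=0$ for all $e$, provided that $n$ and $t$ are large.
\end{lemma}

\begin{proof}
\textbf{Claim.} We have $\hat\lambda=Z(p,\kappa(\beta))+o(1)$.

\medskip\noindent\textbf{Proof of the Claim.} Let $v$ be a positive vertex. The circles $s=-\frac34$ of the adjacent cylinders bound a region $\Omega'_v\supset\Theta_v$. For a holomorphic vector field $X$ put
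\[
P_e(X)\coloneqq\frac{e^{2t}}{it}\int_{s=-3/4}\vartheta_X .
\]
On $\Omega'_v$, \eqref{hopfis} and \eqref{lower} with $\delta'=\frac12$ give $|\bar\partial u|^2=O(t^4e^{-3t})$. By \eqref{cons},
\begin{equation}\label{sumP}
\textstyle\sum_{e\text{ at }v}P_e(X)=o(1).
\end{equation}

Suppose that $X(p_e)=0$. On the circle we have $u=U_v$, and \eqref{tails} gives $X(u)/u_\zeta=-t^{-1}(X'(p_e)+o(1))$. Since $\vartheta_X=\Hopf(u)X(u)/\partial u$, it follows that
\begin{equation}\label{resP}
P_e(X)=\kappa_eX'(p_e)+o(1)\qquad\text{if }X(p_e)=0 .
\end{equation}

In an affine coordinate $X$ is a quadratic polynomial. Hence $X'(a)+X'(b)=2(X(a)-X(b))/(a-b)$. The linear forms
\[
P^*_e(X)\coloneqq\sum_{e'\neq e\text{ at }v}k^v_{ee'}\Big(X'(p_e)-\frac{2X(p_e)}{p_e-p_{e'}}\Big)
\]
therefore satisfy \eqref{sumP} and \eqref{resP} without error terms. By \eqref{resP}, $P_e-P_e^*=a_eX(p_e)+o(1)$ for some numbers $a_e$. Evaluations at two or three distinct points are linearly independent, so \eqref{sumP} gives $a_e=o(1)$.

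Now take the Killing field $X=c+\bar cw^2$ in the chart at $p_e$. The flux of $\im\vartheta_X$ out of $\Omega'_{e^+}$ through $C_e$ is
\[
te^{-2t}\re P_e(X)=2te^{-2t}\Big(\re\Big[c\sum_{e'}k^{e^+}_{ee'}/w_{e'}\Big]+o(1)\Big).
\]
At $e^-$ we apply the same computation to $(\bar u,\bar X)$. This replaces $c$ and $w_{e'}$ by their conjugates. So the two fluxes add up to $2te^{-2t}(\re(c\bar Z_e)+o(1))$. By \eqref{noether} on $\{|s|\le\frac34\}$, and since $|u|=o(1)$ on $N_e$, this sum also equals
\[
-2\int_{N_e}\rho\,\re\big(X(u)\bar\lambda_e\big)\psi\,ds\,d\theta=-\ell^t_e\re(c\bar\lambda_e)+o(|\lambda_e|).
\]
As $c$ is arbitrary, the Claim follows.

\medskip
By the Claim the truncation in $p_{\rm new}$ is inactive, and so $\Pi\hat\lambda=0$. This means that $\hat\lambda=(X(p_e^0))_e$ for a Killing field $X$ of size at most $C|\hat\lambda|$. We integrate \eqref{noether} for this field over the closed surface, and get
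\[
\sum_e\re\big(X(p_e)\overline{\hat\lambda_e}\big)=o(|\hat\lambda|^2).
\]
Since $|p-p^0|\le r$, we obtain $|\hat\lambda|^2\le(Cr+o(1))|\hat\lambda|^2$. Hence $\hat\lambda=0$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{main})]
For every large $t$, Lemmas \ref{fixed} and \ref{lambda} give a harmonic map $u:\Sigma\to\Sph$. By \eqref{hopfis} its Hopf differential is not zero, so $u$ is neither holomorphic nor antiholomorphic.

Each set $\{|s|\le\frac34\}$ is mapped into a small disc around $p_e$, and $u=U_v$ on the rest of the surface. Therefore $\deg u=\sum_v\sigma_vD_v$, where $D_v$ is the degree of the rational map used at $v$. It equals $\frac12\sum_{e\text{ at }v}m_e-\frac12$ if $v$ is trivalent, and $\frac12\sum_{e\text{ at }v}m_e$ if $v$ is bivalent. Every edge joins vertices of opposite signs, so the $m_e$ cancel:
\[
\deg u=-\frac12\sum_{v\text{ trivalent}}\sigma_v=d .
\]

Outside the small discs, the sphere is covered $\sum_vD_v$ times. So $E(u)\to\infty$ as $t\to\infty$. Finally $\hat q=q+\beta+o(1)$, with $\|\beta\|/\|q\|\le K/R$. Hence $-\Hopf(u)/\|\Hopf(u)\|\in\mathcal O$ for large $n$ and $t$. The open set $\mathcal O$ was arbitrary.
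\end{proof}

\begin{proof}[Proof (of Theorem \ref{classif})]
By reflection of the target we may assume $d\ge0$, and $d=0$ is trivial. For $1\le d\le g-1$ we apply Theorem \ref{main}. For $d\ge g$, by \cite{EW}, a harmonic map exists if and only if $\Sigma$ has a meromorphic function of degree $d$. We recall when this happens \cite{ACGH}.

If $d\ge g+1$, a general line bundle of degree $d$ has at least two independent sections and no base point, so such a function exists. Let $d=g$. A torus has no function of degree one. If $g\ge3$ and $\Sigma$ is not hyperelliptic, projecting the canonical curve from $g-2$ general points on it gives a function of degree $g$. If $\Sigma$ is hyperelliptic, a function of degree $g$ defines a special linear series. It therefore factors through the double cover, and so it exists exactly when $g$ is even.
\end{proof}

\appendix
\section{Appendix}

\subsection{Nondegeneracy of $\cB_q$}\label{A:nondeg}

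\begin{proof}[Proof (of Proposition \ref{nondeg})]
The differentials with simple zeros form a connected open dense subset of $\cQ$. On it $\mathcal N(q)\coloneqq\|q\|$ is real analytic, and its holomorphic Hessian is $\partial\partial\mathcal N=-\frac14\cB_q$. It suffices to show that $\det\partial\partial\mathcal N\not\equiv0$.

Choose a point $x_*$ at which the vanishing orders of $\cQ$ are $0,1,\dots,3g-4$. If $g\ge3$, the differentials vanishing twice at $x_*$ form a linear system of degree $4g-6\ge2g$, which has no base point. By Bertini's theorem, some $q_*$ has a double zero at $x_*$ and all its other zeros simple. If $g=2$, let $q_*$ be the square of a $1$-form vanishing at $x_*$. It has a second double zero at the conjugate point. All of $\cQ$ is then invariant under the hyperelliptic involution, so this only doubles the logarithmic term below.

For $q$ near $q_*$ we can write $q=(y^2-a)\,dy^2$ near $x_*$, and $q=y\,dy^2$ near the simple zeros, with $y$ and $a$ holomorphic in $q$ \cite[\S3]{HM}. The function $a(q)$ is a nonzero constant times $\oint\sqrt q$, taken around $x_*$. With $y=\frac12(\xi+a/\xi)$,
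\[
\int_{\sqrt{|a|}<|\xi|<\xi_0}|q|=\frac\pi8\int_{\sqrt{|a|}}^{\xi_0}\Big(\varrho^4+4|a|^2+\frac{|a|^4}{\varrho^4}\Big)\frac{d\varrho}\varrho=-\frac\pi4|a|^2\log|a|+\text{a polynomial in }|a|^2 .
\]
The rest of the surface contributes a real analytic function of $q$. So $a^{3g-3}\det\partial\partial\mathcal N$ is a polynomial in $\log|a|$ whose coefficients are real analytic near $q_*$. Its top coefficient is a nonzero multiple of $|a|^{6g-6}\det\partial\partial a$.

Suppose that $\det\partial\partial\mathcal N\equiv0$. The logarithm is transcendental over convergent power series. Restricting to real segments issuing from $q_*$, we find $\det\partial\partial a\equiv0$. We show that this is false.

Up to a constant, $\partial\partial a(\alpha,\beta)=\oint\alpha\beta\,q^{-3/2}$. Take a coordinate $x$ centred at $x_*$ with $q_*=(x^2+O(x^3))\,dx^2$. Take a basis $\alpha_j=(x^j+O(x^{j+1}))\,dx^2$ of $\cQ$, where $0\le j\le3g-4$. Put $q=q_*-\epsilon^2\alpha_0$ and $x=\epsilon y$. As $\epsilon\to0$, the form converges, after rescaling the basis, to
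\[
(P_1,P_2)\longmapsto\oint_{|y|=2}P_1P_2\,(y^2-1)^{-3/2}\,dy
\]
on polynomials of degree at most $3g-4$.

Substitute $y=\frac12(\xi+1/\xi)$ and use $(\xi-1/\xi)^{-2}=\sum_{l\ge1}l\,\xi^{-2l}$. On the Chebyshev polynomials $T_j,T_k$ the form takes the value $2\pi i\max(j,k)$ if $j\equiv k\pmod2$, and $0$ otherwise. For $j_1<\dots<j_l$ we have
\[
\det\big(\max(j_b,j_c)\big)_{b,c}=\pm j_l\prod_b(j_{b+1}-j_b).
\]
Since $3g-4\ge2$, both the even block and the odd block are invertible.
\end{proof}

\subsection{Rational maps with three critical points}\label{A:WKB}

\begin{proof}[Proof (of Lemma \ref{WKB})]
Put $D=\frac12(m_1+m_2+m_3-1)$. In the symmetric group on $D$ letters, take an $m_1$-cycle and an $m_2$-cycle that share $m_1+m_2-D$ consecutive letters, traversed in opposite orders. Their product is an $m_3$-cycle. Riemann's existence theorem gives a rational map $f$ of degree $D$, with local degrees $m_i$ at $0,1,\infty$ and distinct critical values, which we normalize to be $0,1,\infty$. Its Schwarzian derivative is determined by its three double poles:
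\begin{equation}\label{schw}
\{f,x\}\,dx^2=\tfrac12\big(\omega_{(1,1,1)}-\omega_m\big).
\end{equation}

To control the constants, we first let $m$ be real and solve \eqref{schw} in the upper half-plane. Put $W_i=t\zeta_i$. In these coordinates $f$ is a quotient of solutions of $y''=(\frac14+V)y$. The differential $V\,dW^2$ depends only on the ratios of the $m_i$. It has at most simple poles at the punctures, and its other poles are the zeros of $\omega_m$. So $\int|V|\,|dW|=O(1/t)$ along horizontal trajectories that stay away from these zeros.

We apply the Liouville--Green estimate \cite[Ch.~6, \S11]{Ol}. The solution that decays at the $i$-th puncture, suitably normalized, satisfies
\begin{equation}\label{LG}
y_i=e^{-W_i/2}(1+O(1/t)).
\end{equation}
This holds on $\{\re\zeta_i\ge\delta\}$ for each $\delta>0$. It also holds along the whole real interval joining the $i$-th puncture to the $j$-th, which is a horizontal trajectory because $\omega_m>0$ on $\R$. On this interval $W_j=-W_i$, so
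\[
y_i/y_j=e^{-W_i}(1+O(1/t)).
\]
The left side is a M\"obius function of $f$, tending to $0$ and to $\infty$ at the two ends. Thus $f$ has three distinct limits at the punctures. We normalize them to be $0,1,\infty$.

Let $c_i(m)$ be the limit of $e^{W_i}x_i(f)$ at the $i$-th puncture. We compare the last formula at the two ends of the interval. This shows that $c_i(m)c_j(m)$ tends to a nonzero constant, which depends only on the coordinates $x_i,x_j$. Hence $c_i(m)^2$ tends to a nonzero absolute constant. The function $c_i(m)$ is continuous on the connected set of large real $m$ in any closed convex cone on which the triangle inequalities are strict. So $c_i(m)$ itself tends to an absolute constant $c_i\neq0$.

Return to integer $m$, so that $f$ is single valued. The derivative of $1/x_i(f)$ in $W_i$ is a constant multiple of $y_i^{-2}$. By \eqref{LG} it equals $c_i(m)^{-1}e^{W_i}(1+O(1/t))$ on $\{\re\zeta_i\ge\delta\}$. We integrate it from a real point with $\re\zeta_i=\delta$, where $1/x_i(f)=O(e^{t\delta})$. We go first around the cylinder and then along it. This gives the stated asymptotics on $\{\re\zeta_i\ge2\delta\}$.
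\end{proof}

\subsection{Quadratic differentials for a nearby conformal structure}

Fix $3g-3$ interior points of $N$ at which evaluation is an isomorphism on $\cQ$. ``Piecewise'' refers to the decomposition into $N$ and $\Omega$.

\begin{lemma}\label{linear}
Let $\mu$ vanish on $N$ and be $o(1)$ in $C^{0,1/2}(\Omega)$, and let $J$ be the corresponding structure on $X_t$. Let $\varphi$ be supported in a fixed compact subset of the interior of $N$, with $\varphi=o(1)$ in $C^{0,1/2}$. Let $\alpha_t$ be bounded holomorphic quadratic differentials on $X_t$. For large $t$ there is a unique quadratic differential $\check q$ for $J$ that solves $\bar\partial\check q=\varphi$ and agrees with $\alpha_t$ at the chosen points. Moreover $\check q=\alpha_t+o(1)$ in piecewise $C^{0,1/2}$.
\end{lemma}

\begin{proof}
The Beurling transform preserves functions that are $C^{0,1/2}$ on each side of a smooth curve \cite[Ch.~1]{Ve}. In each chart of a fixed finite atlas, the Neumann series for the Beltrami equation therefore gives a $J$-holomorphic coordinate which is $o(1)$-close to the original one in piecewise $C^{1,1/2}$. The new transition maps are holomorphic. So they are $o(1)$-close to the old ones with all derivatives, on slightly smaller overlaps.

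Patching the coordinate changes gives a homeomorphism, close to the identity in piecewise $C^{1,1/2}$, that carries $J$ to a structure $C^\infty$-close to that of $\Sigma$. On $\Sigma$ the operator $\bar\partial$ on quadratic differentials is onto, because $H^1(\Sigma,K_\Sigma^2)=0$. Together with evaluation at the chosen points, it is an isomorphism from $C^{1,1/2}$ onto $C^{0,1/2}\oplus\C^{3g-3}$. This remains true for nearby structures, and the inverse depends continuously on the structure. The assertions follow.
\end{proof}

\end{document}
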